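\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\tr}{\operatorname{tr}}

\begin{document}

\title{Martingales on Manifolds as Limits of Harmonic Maps,\\
with Converses to the Theorems of Fatou and Kendall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

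\begin{abstract}
A harmonic map sends Brownian motion to a martingale. We prove an approximate
converse. Fix a compact Riemannian manifold $M$ with boundary, of dimension at
least two, for instance the unit disc. We show that every continuous martingale
issued from a point of a Riemannian manifold $N$ is, up to parametrization, a
limit in law of images of Brownian motion on $M$ under smooth harmonic maps.
Nothing is assumed about the curvature, completeness or size of $N$. The same
construction gives a Riemannian form of the Poletsky--Rosay theorem: the convex
envelope of a function on $N$ is the infimum of its boundary averages along
harmonic maps. We then characterize the targets for which two classical
properties of harmonic functions persist. Near a compact set, harmonic maps
depend uniformly continuously on their boundary values in $L^1$ if and only if
the target has convex geometry in the sense of Kendall. They satisfy Fatou's
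theorem on radial limits if and only if the target carries a strictly convex
function there.
\end{abstract}

\section{Introduction}

A harmonic function composed with Brownian motion is a local martingale, and much
of the boundary theory of harmonic functions can be read off from this fact. It
remains true when the target is curved. A connection on a manifold $N$ determines
a class of continuous martingales on $N$, and harmonic maps are exactly the maps
which send Brownian motion into this class (see Meyer \cite{Me}, Darling
\cite{Da} and the book \cite{Em}). The role of linear functions is taken over by
geodesically convex functions, which harmonic maps pull back to subharmonic
functions \cite{Is}.

Kendall \cite{Ke1} built a theory of the Dirichlet problem on these facts. His
hypothesis, called convex geometry, is the existence of a nonnegative convex
function on the square of the target which vanishes exactly on the diagonal. It
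holds in the regular balls of Hildebrandt, Kaul and Widman \cite{HKW} and
J\"ager and Kaul \cite{JK}. It implies that two harmonic maps whose boundary
values are close in the mean are close in the interior. Convexity also governs
the known extensions of Fatou's theorem on boundary limits. These were obtained
by Avil\'es, Choi and Micallef \cite{ACM} for regular balls, and by Benoist and
Hulin \cite{BH} for bounded maps into spaces of nonpositive curvature.

All of these results give sufficient conditions. Kendall \cite{Ke2,Ke3} also
proved converse statements, in which convex functions are recovered from
properties of the class of all martingales. His propeller \cite{Ke4} shows that
it is not enough to look at geodesics, and Assimos and Jost \cite{AJ} used it to
place harmonic images of closed surfaces in particular regions of the sphere. To
our knowledge no general converse has been proved for harmonic maps on a given
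domain, even the disc. The two classes of objects look very different. A
martingale can choose its direction as an arbitrary function of its past, whereas
a harmonic map solves a determined elliptic system. The problem is to decide
whether harmonic maps nevertheless detect every failure of convexity that
martingales detect.

In complex analysis the corresponding problem has a well known answer. Poletsky
\cite{Po} and Bu and Schachermayer \cite{BS} proved that the largest
plurisubharmonic minorant of a function is the infimum of its boundary averages
along holomorphic discs. The proof in \cite{BS} approximates analytic martingales
by discs. Rosay \cite{Ro} extended the formula to all complex manifolds. A
version for conformal minimal discs in Euclidean space is due to Drinovec
Drnov\v sek and Forstneri\v c \cite{DF}; see also \cite{ADFL}. These proofs rest
on holomorphic function theory, directly or through the Weierstrass
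representation. That tool is not available for a general Riemannian target, or
for domains of higher dimension.

We have two aims. The first is to solve the problem for all targets and all
compact domains $M$ of dimension at least two. Let $Z$ be Brownian motion on $M$,
started at an interior point $o$ and stopped at the boundary, and let $\omega$ be
its exit law. We show that every martingale starting at $p\in N$ is a limit in
law of unparametrized curves $f(Z)$, where $f:M\to N$ is harmonic and $f(o)=p$
(Theorem \ref{thm:main}). We also show that the largest convex minorant of an
upper semicontinuous function $\varphi$, bounded from below, is
\[
\widehat\varphi(p)=\inf\Big\{\int_{\partial M}\varphi\circ f\,d\omega:\
f:M\to N\text{ harmonic},\ f(o)=p\Big\}
\]
(Theorem \ref{thm:envelope}). The second aim is to prove that the classical
convexity hypotheses are necessary. Convex geometry is necessary for stability of
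the Dirichlet problem in the mean (Theorem \ref{thm:kendall}), and a strictly
convex function is necessary for Fatou's theorem (Theorem \ref{thm:fatou}).

We replace a martingale by a walk along short geodesics and store its successive
steps in thinner and thinner boundary layers. Encoding martingale differences by
widely separated frequencies is an old idea, used by Bourgain \cite{Bo} and in
\cite{BS}. Wolff \cite{Wo} used gap series to disprove Fatou's theorem for the
$p$-Laplacian. The difficulty here is to correct the resulting approximate
solutions. The linearized harmonic map equation has no maximum principle, and the
bound for its inverse gets worse with every layer. Our main estimate shows that
the length of the geodesics which can be added in one layer does not depend on
that bound. It depends only on the target, so the construction can be repeated as
often as we wish.

Section 2 collects the facts we need about harmonic maps, martingales and Green
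potentials. In Section 3 we attach one layer of geodesics to a harmonic map. In
Section 4 we iterate this operation and approximate martingales. Section 5
contains the formula for convex envelopes and the converse to Kendall's theorem.
Section 6 deals with Fatou's theorem.

In the whole paper $M$ is a compact connected Riemannian manifold of dimension
$m\geqslant2$ with smooth nonempty boundary, and $o$, $Z$, $\omega$ are as above.
We write $\tau$ for the time at which $Z$ reaches $\partial M$. Harmonic maps on
$M$ are smooth up to the boundary. Targets are smooth and have no boundary, but
they may be incomplete. In particular, an open subset of a target is again a
target.

\section{Preliminaries on Harmonic Maps, Martingales and Green Potentials}

\subsection{Harmonic Maps, Martingales and Convex Functions}

We refer to \cite{Em} for stochastic calculus on manifolds. Let $N$ carry a
torsion-free connection, which is the Levi-Civita connection if $N$ is
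Riemannian. In a chart its Christoffel symbols form a symmetric bilinear map
$\Gamma(y):\R^d\times\R^d\to\R^d$. We also apply $\Gamma(y)$ to matrices, by
linear extension of $\Gamma(y)(v\otimes v')=\Gamma(y)(v,v')$. Geodesics solve
$\ddot\gamma+\Gamma(\gamma)(\dot\gamma,\dot\gamma)=0$. A map $f:M\to N$ is
harmonic if
\begin{equation}\label{eq:harmonic}
\cH(f):=\Delta f+\Gamma(f)(\nabla f,\nabla f)=0,
\end{equation}
where the two gradients are contracted with the metric of $M$. A martingale is a
continuous semimartingale $(X_t)_{0\leqslant t\leqslant1}$ which in charts
satisfies
\begin{equation}\label{eq:mart}
dX=dW-\tfrac12\Gamma(X)\,d[W],
\end{equation}
where $W$ is a local martingale and $[W]$ is its matrix of quadratic
covariations.

A function $u:N\to\R$ is called convex if it is continuous and is convex along
every geodesic segment. For a locally bounded function, continuity follows from
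the second condition. Indeed, for $v$ in a small ball of $T_yN$ and
$|t|\leqslant1$, convexity on $[-1,1]$ bounds $|u(\exp_y tv)-u(y)|$ by a constant
times $|t|$. By a strictly convex function we always mean a smooth function with
positive definite Hessian.

\begin{thm}\label{thm:known}
Let $N$ be a Riemannian manifold.

(1) If $u$ is convex and $\rho$ is strictly convex on an open set, then near any
compact subset of it $u+\rho$ is a uniform limit of strictly convex functions.

(2) If $u$ is convex and $f$ is harmonic, then $u\circ f$ is subharmonic.

(3) A map into $N$ which is a locally uniform limit of harmonic maps on an open
set is smooth and harmonic there.
\end{thm}

Part (1) is the approximation theorem of Greene and Wu \cite{GW}. Part (2) is the
chain rule when $u$ is smooth, and follows in general by applying (1) on small
balls. Part (3) follows from the interior estimates for harmonic maps into small
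balls \cite{GH}.

A map between manifolds with connections is affine if its second fundamental form
vanishes. Composition with an affine map preserves geodesics, harmonic maps and
martingales, and pulls convex functions back to convex functions. The next lemma
therefore allows us to work in a single chart.

\begin{lem}\label{lem:chart}
There are an open set $\widetilde N\subset\R^d$ with a torsion-free connection
and affine maps $\iota:N\to\widetilde N$ and $\pi:\widetilde N\to N$ such that
$\pi\circ\iota$ is the identity.
\end{lem}

\begin{proof}
Let $\iota$ be an embedding of $N$ in some $\R^d$. Let $\widetilde N$ be a
tubular neighbourhood, identified with the normal bundle, and let $\pi$ be the
bundle projection. Over a trivializing open set of $N$, take the product of the
given connection and the flat connection of the fibre. Both $\iota$ and $\pi$ are
affine for it. At each point, their second fundamental forms are affine functions
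of the Christoffel symbols of $\widetilde N$. Hence they still vanish when the
product connections are glued by a partition of unity pulled back from $N$.
\end{proof}

We regard $N$ as a subset of $\widetilde N$. The connection of $\widetilde N$
need not come from a metric, and we shall never apply Theorem \ref{thm:known} to
it.

For continuous curves $c,c'$ on compact intervals, the Fr\'echet distance is
\[
d_F(c,c')=\inf_{a,a'}\ \sup_{0\leqslant t\leqslant1}
\operatorname{dist}\big(c(a(t)),c'(a'(t))\big),
\]
where $a,a'$ are continuous nondecreasing surjections from $[0,1]$ onto the two
parameter intervals. Identifying curves at distance zero, we obtain the separable
metric space of unparametrized curves. A continuous map between manifolds induces
a continuous map between these spaces. Convergence in law of random curves refers
to $d_F$, and we measure it by the Prokhorov distance.

\subsection{Green Potentials and Oscillating Harmonic Functions}

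Let $G$ be the Green operator of $M$, so that $-\Delta Gg=g$ and $Gg=0$ on
$\partial M$. Let $\delta$ be the distance to $\partial M$. Fix an exponent
$q>m$ and put
\[
\cW=\{w\in W^{2,q}(M;\R^d):\ w=0\text{ on }\partial M\}.
\]
Then $G$ is an isomorphism from $L^q$ onto $\cW$, and $\cW$ is compactly embedded
in $C^1$. In particular,
\begin{equation}\label{eq:lip}
|\nabla Gg|\leqslant C\|g\|_\infty,\qquad |Gg|\leqslant C\|g\|_\infty\,\delta .
\end{equation}
Our estimates use the norms
\[
\|g\|_*=\sup_M G|g|\quad(g\in L^q),\qquad
\|w\|_\Delta=\|\Delta w\|_*\quad(w\in\cW).
\]
The first is the Kato norm of potential theory. It plays the part that BMO norms
play in Tevzadze's treatment \cite{Te} of backward equations with quadratic
growth. We have $\|g\|_*\leqslant C\|g\|_{L^q}$. Since $G$ has a positive kernel,
\begin{equation}\label{eq:cs}
\|gg'\|_*^2\leqslant\|g^2\|_*\,\|g'^2\|_*
\end{equation}
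for scalar functions $g,g'$.

\begin{lem}\label{lem:kato}
For $w\in\cW$ we have $\|w\|_\infty\leqslant\|w\|_\Delta$ and
$\||\nabla w|^2\|_*\leqslant\|w\|_\Delta^2$.
\end{lem}

\begin{proof}
The first bound follows from $w=-G\Delta w$. For the second, apply $G$ to the
identity $\Delta|w|^2=2|\nabla w|^2+2w\cdot\Delta w$. This gives
$2G|\nabla w|^2=-|w|^2-2G(w\cdot\Delta w)\leqslant2\|w\|_\Delta^2$.
\end{proof}

The assumption $m\geqslant2$ enters through the following lemma.

\begin{lem}\label{lem:h}
There are harmonic functions $h_k:M\to[-1,1]$ with the following properties as
$k\to\infty$.

(1) On $\partial M$, the indicator functions of $\{h_k=1\}$ and $\{h_k=-1\}$ both
converge weakly-$*$ to $\frac12$ in $L^\infty(\omega)$.

(2) $h_k$ and $\nabla h_k$ tend to zero locally uniformly in the interior of $M$.

(3) $\||\nabla h_k|^2\|_*\leqslant1$, and
\[
\alpha_k:=\big\|\,|h_k|+|\nabla h_k|+\delta|\nabla h_k|^2\big\|_*\longrightarrow0 .
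\]
\end{lem}

\begin{proof}
Since $m\geqslant2$, the measure $\omega$ has no atoms. Partition $\partial M$
into finitely many Borel sets of diameter at most $1/k$, and divide each of them
into a positive and a negative half of equal measure. Choose compact subsets
$C_k^+$ and $C_k^-$ of the unions of the positive and of the negative halves,
each of measure at least $\frac12-\frac1k$. Let $h_k$ be the harmonic extension
of a smooth function $\partial M\to[-1,1]$ which equals $\pm1$ on $C_k^\pm$.

The convergence in (1) holds against continuous functions, and hence against all
of $L^1(\omega)$. It follows that the boundary values of $h_k$ tend weakly-$*$ to
zero. The harmonic measure of any interior point is absolutely continuous with
respect to $\omega$, so $h_k\to0$ at every interior point. Interior estimates
give (2).

The function $h_k^2+2G|\nabla h_k|^2$ is harmonic and at most one on the
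boundary. This proves the first part of (3). For $s>0$ let $\chi_s$ be the
indicator function of $\{\delta<s\}$. By (2) and \eqref{eq:cs},
\[
\limsup_{k\to\infty}\alpha_k\leqslant\|\chi_s\|_*+\|\chi_s\|_*^{1/2}+s .
\]
The right side tends to zero with $s$, because
$\|\chi_s\|_*\leqslant C\|\chi_s\|_{L^q}$.
\end{proof}

\section{Attaching Geodesics to the Boundary of a Harmonic Map}

In this section $N$ is an open subset of $\R^d$ with Christoffel symbols
$\Gamma$. All lengths are Euclidean, and $|\Gamma|$, $|\Gamma'|$ denote the
operator norms of $\Gamma$ and of its derivative.

If $\gamma$ is a geodesic and $h$ is a harmonic function, then $\gamma\circ h$ is
a harmonic map. Given a harmonic map $f$ and a vector field $V$ along it, we
therefore expect $\exp_f(h_kV)$ to be almost harmonic for large $k$. This map is
close to $f$ in the interior. On the boundary it alternates between $\exp_fV$ and
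$\exp_f(-V)$. We shall correct it to a harmonic map without changing its boundary
values.

\begin{defn}
A pair $(y,v)\in N\times\R^d$ is admissible if the geodesic
$\gamma(t)=\exp_y(tv)$ is defined for $|t|\leqslant1$ and satisfies there
\begin{equation}\label{eq:adm}
|\Gamma(\gamma)|\,|\dot\gamma|<\tfrac18,\qquad
|\Gamma'(\gamma)|\,|\dot\gamma|^2<\tfrac14 .
\end{equation}
The set of admissible pairs is denoted by $\cV$.
\end{defn}

The set $\cV$ is open and contains $N\times\{0\}$. If $(y,v)\in\cV$ and
$|t|\leqslant1$, then $(y,tv)\in\cV$.

The linearization of \eqref{eq:harmonic} at a $C^1$ map $f:M\to N$ is
\[
L_fw=\Delta w+2\Gamma(f)(\nabla f,\nabla w)+(\Gamma'(f)w)(\nabla f,\nabla f).
\]
In order to prescribe the value at $o$ later on, we let our maps depend on a
parameter $\lambda$ in a compact metric space $\Lambda$. A family means a
continuous map from $\Lambda$ to $C^\infty(M;\R^d)$.

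\begin{defn}
A family $(f_\lambda)$ of harmonic maps $M\to N$ is regular if there is a
constant $C_0$ such that
\begin{equation}\label{eq:regular}
\|w\|_\Delta\leqslant C_0\|L_{f_\lambda}w\|_*
\qquad(w\in\cW,\ \lambda\in\Lambda).
\end{equation}
If $\Lambda$ is a point, we speak of a regular harmonic map.
\end{defn}

A family of constant maps is regular, since then $L_{f_\lambda}=\Delta$.

Fix a regular family $(f_\lambda)$ and a family $(V_\lambda)$ such that
$(f_\lambda(x),V_\lambda(x))\in\cV$ for all $x$ and $\lambda$. We drop $\lambda$
from the notation and put
\[
\Psi(x,t)=\exp_{f(x)}(tV(x)),\qquad u_k(x)=\Psi(x,h_k(x)).
\]
The maps $\Psi$ take values in one compact subset of $N$, and each of their
derivatives is bounded uniformly in $\lambda$. Until the end of the section,
constants may depend on the two families, but not on $k$ or $\lambda$ unless this
is indicated. Terms written $o(1)$ tend to zero as $k\to\infty$, uniformly in
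$\lambda$ and $w$.

\begin{lem}\label{lem:residual}
We have $\||\nabla u_k|^2\|_*\leqslant C$ and
$\|\cH(u_k)\|_*\leqslant C\alpha_k$.
\end{lem}

\begin{proof}
All derivatives of $\Psi$ below are evaluated at $(x,h_k(x))$. The first bound
follows from
\begin{equation}\label{eq:grad}
\nabla u_k=\nabla_x\Psi+\Psi_t\otimes\nabla h_k .
\end{equation}
Since $\Delta h_k=0$, we also have
\begin{align*}
\cH(u_k)={}&\big(\Delta_x\Psi+\Gamma(\Psi)(\nabla_x\Psi,\nabla_x\Psi)\big)
+2\big\langle\nabla_x\Psi_t+\Gamma(\Psi)(\nabla_x\Psi,\Psi_t),\nabla h_k\big\rangle\\
&+\big(\Psi_{tt}+\Gamma(\Psi)(\Psi_t,\Psi_t)\big)|\nabla h_k|^2 .
\end{align*}
The first bracket vanishes at $t=0$, because $f$ is harmonic. The last bracket
vanishes identically, because $\Psi(x,\cdot)$ is a geodesic. Thus
$|\cH(u_k)|\leqslant C(|h_k|+|\nabla h_k|)$.
\end{proof}

The next lemma is the main estimate of the paper. The operator $L_{u_k}-L_f$ need
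not be small compared with $1/C_0$, so a direct perturbation argument is not
available. Instead we use the fact that its large coefficients are concentrated
near the boundary, where the lower order terms of $L_f$ have little effect.

\begin{lem}\label{lem:linear}
For all large $k$ and all $w\in\cW$ we have
$\|w\|_\Delta\leqslant4C_0\|L_{u_k}w\|_*$.
\end{lem}

\begin{proof}
Write $L_f=\Delta+B$ and $L_{u_k}=L_f+E_k$. We have
$|u_k-f|+|\nabla_x\Psi-\nabla f|\leqslant C|h_k|$. Together with \eqref{eq:adm}
and \eqref{eq:grad}, this gives
\begin{equation}\label{eq:Ek}
|E_kw|\leqslant\tfrac14|\nabla h_k||\nabla w|+\tfrac14|\nabla h_k|^2|w|
+C|h_k||\nabla w|+C(|h_k|+|\nabla h_k|)|w| .
\end{equation}
From \eqref{eq:cs} and Lemmas \ref{lem:kato} and \ref{lem:h} we obtain
\begin{equation}\label{eq:half}
\|E_kw\|_*\leqslant\big(\tfrac12+o(1)\big)\|w\|_\Delta\qquad(w\in\cW).
\end{equation}
For bounded $g$, inserting \eqref{eq:lip} in \eqref{eq:Ek} gives instead
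\begin{equation}\label{eq:bounded}
\|E_kGg\|_*\leqslant C\alpha_k\|g\|_\infty .
\end{equation}

We combine these two bounds to show that
\begin{equation}\label{eq:decouple}
\|E_kGBw\|_*\leqslant o(1)\|w\|_\Delta .
\end{equation}
Assume that $\|w\|_\Delta=1$. Since $|Bw|\leqslant C(|w|+|\nabla w|)$, Lemma
\ref{lem:kato} gives $\||Bw|^2\|_*\leqslant C$. For $R>0$ write $Bw=g_1+g_2$,
where $g_1$ equals $Bw$ on $\{|Bw|\leqslant R\}$ and vanishes elsewhere. Then
$\|g_1\|_\infty\leqslant R$ and $\|Gg_2\|_\Delta=\|g_2\|_*\leqslant C/R$. Apply
\eqref{eq:bounded} to $g_1$ and \eqref{eq:half} to $Gg_2$. The result is
$\|E_kGBw\|_*\leqslant C(\alpha_kR+R^{-1})$, and the choice $R=\alpha_k^{-1/2}$
proves \eqref{eq:decouple}.

Finally, put $w_1=w-GBw$. Then $w_1\in\cW$ and $\Delta w_1=L_fw$. By
\eqref{eq:half}, \eqref{eq:decouple} and \eqref{eq:regular},
\[
\|E_kw\|_*\leqslant\|E_kw_1\|_*+\|E_kGBw\|_*
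\leqslant\big(\tfrac12+o(1)+o(1)C_0\big)\|L_fw\|_* .
\]
For large $k$ the last factor in brackets is at most $\frac34$. Therefore
$\|L_{u_k}w\|_*\geqslant\frac14\|L_fw\|_*$, and \eqref{eq:regular} finishes the
proof.
\end{proof}

We can now solve the nonlinear equation.

\begin{thm}\label{thm:attach}
Let $(f_\lambda)$ be a regular family, and let $(V_\lambda)$ be a family with
$(f_\lambda,V_\lambda)\in\cV$ everywhere. For every large $k$ there is a regular
family $(F_{k,\lambda})$ of harmonic maps $M\to N$ such that
$F_{k,\lambda}=\exp_{f_\lambda}(h_kV_\lambda)$ on $\partial M$, and
\[
\lim_{k\to\infty}\ \sup_{\lambda\in\Lambda}\
\big\|F_{k,\lambda}-\exp_{f_\lambda}(h_kV_\lambda)\big\|_\infty=0 .
\]
\end{thm}

\begin{proof}
Write $u=u_k$ and $\cW_r=\{z\in\cW:\|z\|_\Delta<r\}$. For small $r\leqslant1$,
all maps $u+z$ with $z\in\cW_r$ take values in a fixed compact subset of $N$, and
\[
|(L_{u+z}-L_u)w|\leqslant C\big(|z||\nabla u|+|\nabla z|\big)|\nabla w|
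+C\big(|z||\nabla u|^2+|\nabla z||\nabla u|+|\nabla z|^2\big)|w| .
\]
By \eqref{eq:cs} and Lemmas \ref{lem:kato} and \ref{lem:residual},
\[
\|(L_{u+z}-L_u)w\|_*\leqslant C_1r\|w\|_\Delta .
\]
Take $r\leqslant1/(8C_0C_1)$. For large $k$, Lemma \ref{lem:linear} then yields
\begin{align}
\|w\|_\Delta&\leqslant8C_0\|L_{u+z}w\|_*
&&(z\in\cW_r,\ w\in\cW),\label{eq:stable}\\
\|z-z'\|_\Delta&\leqslant8C_0\|\cH(u+z)-\cH(u+z')\|_*
&&(z,z'\in\cW_r).\label{eq:unique}
\end{align}
For the second inequality, integrate the linearization along the segment from
$z'$ to $z$ and compare the result with $L_u(z-z')$.

Let $I$ be the set of $s\in[0,1]$ for which the equation
\begin{equation}\label{eq:path}
\cH(u+z)=(1-s)\cH(u)
\end{equation}
has a solution $z\in\cW_r$. It contains $0$. By \eqref{eq:unique} and Lemma
\ref{lem:residual}, the solution is unique and, for large $k$, satisfies
\begin{equation}\label{eq:small}
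\|z\|_\infty\leqslant\|z\|_\Delta\leqslant C\alpha_k\leqslant r/2 .
\end{equation}
The operator $L_{u+z}:\cW\to L^q$ is a compact perturbation of $\Delta$. It is
injective by \eqref{eq:stable}, and hence invertible. By the inverse function
theorem, $I$ is open in $[0,1]$.

A solution of \eqref{eq:path} satisfies $|\Delta z|\leqslant C|\nabla z|^2+C(k)$.
The Gagliardo--Nirenberg inequality
$\|\nabla z\|_{L^{2q}}^2\leqslant C\|z\|_\infty\|z\|_{W^{2,q}}$ therefore gives
\[
\|z\|_{W^{2,q}}\leqslant C\|z\|_\infty\|z\|_{W^{2,q}}+C(k).
\]
For large $k$ the first term on the right can be absorbed, by \eqref{eq:small}.
Thus, for fixed large $k$, the solutions are bounded in $W^{2,q}$ uniformly in
$s$ and $\lambda$. Any sequence of solutions has a subsequence which converges in
$C^1$ and along which $s$ and $\lambda$ converge. By the equation, this
subsequence converges in $\cW$. Its limit lies in $\cW_r$ by \eqref{eq:small}.
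Hence $I$ is closed, and $I=[0,1]$.

Let $z$ be the solution for $s=1$ and put $F_{k,\lambda}=u+z$. This map solves
\eqref{eq:harmonic} with smooth boundary values. By Schauder's estimates it is
smooth, and for fixed $k$ each derivative is bounded uniformly in $\lambda$.
Compactness and uniqueness show that it depends continuously on $\lambda$ in
$C^\infty$. The family is regular by \eqref{eq:stable}, and the asserted
convergence follows from \eqref{eq:small}.
\end{proof}

\begin{rem}
The constant $C_0$ affects how large $k$ has to be, but it does not affect the
set $\cV$. For this reason Theorem \ref{thm:attach} can be iterated with
geodesics whose lengths are fixed in advance.
\end{rem}

\section{Geodesic Walks and the Approximation of Martingales by Harmonic Maps}

We pass from harmonic maps to martingales through a class of discrete processes.
First we show that harmonic maps can follow any such process, and then that these
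processes approximate every martingale. Until Theorem \ref{thm:main}, the target
$N$ is still an open subset of $\R^d$.

\begin{defn}
A geodesic walk of length $n$ from $p$ consists of points $y_\sigma\in N$,
indexed by the words $\sigma$ of length at most $n$ in the letters $\pm1$, and
vectors $v_\sigma$, indexed by the words of length less than $n$, such that
\[
y_\emptyset=p,\qquad (y_\sigma,v_\sigma)\in\cV,\qquad
y_{(\sigma,\pm1)}=\exp_{y_\sigma}(\pm v_\sigma).
\]
Its mesh is the maximum of $|\exp_{y_\sigma}(tv_\sigma)-y_\sigma|$ over $\sigma$
and $|t|\leqslant1$. For $\sigma\in\{\pm1\}^n$, let $\sigma|j$ be its initial
segment of length $j$, and let $c_\sigma$ be the Euclidean polygon with vertices
$y_{\sigma|0},\dots,y_{\sigma|n}$. The law of the walk is the law of $c_\sigma$
when $\sigma$ is uniformly distributed.
\end{defn}

\begin{prop}\label{prop:realize}
Consider a geodesic walk from $p$ of length $n$ and mesh $s$. There is a compact
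set $K\subset N$ with the following property. For every $\eta>0$ there are a
harmonic map $f:M\to K$ with $f(o)=p$ and disjoint closed sets
$A_\sigma\subset\partial M$, $\sigma\in\{\pm1\}^n$, such that

(1) $\omega(A_\sigma)\geqslant(1-\eta)2^{-n}$, and $|f-y_\sigma|\leqslant\eta$ on
$A_\sigma$;

(2) with probability at least $1-\eta$, the point $Z_\tau$ belongs to some
$A_\sigma$, and for this $\sigma$ we have
$d_F(f(Z),c_\sigma)\leqslant\eta+2s$.
\end{prop}

\begin{proof}
We first extend the walk to a smooth map on a cube. For each word $\sigma$ of
length $j-1<n$, choose a smooth function $\beta_\sigma:N\to[0,1]$ which equals
one at $y_\sigma$ and is supported in $\{y:(y,v_\sigma)\in\cV\}$. For each $j$,
choose also smooth functions $\chi_\sigma:[-1,1]^{j-1}\to[0,1]$ with disjoint
supports and $\chi_\sigma(\sigma)=1$. Put
\[
V_j(y;t_1,\dots,t_{j-1})=\sum_{\sigma\in\{\pm1\}^{j-1}}
\beta_\sigma(y)\chi_\sigma(t_1,\dots,t_{j-1})v_\sigma .
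\]
Then $(y,V_j)$ is always admissible. For $t\in[-1,1]^n$ and $\lambda\in N$ define
\[
\Theta_j(y;t)=\exp_y\big(t_jV_j(y;t_1,\dots,t_{j-1})\big),\qquad
\Phi(\lambda;t)=\Theta_n(\cdot\,;t)\circ\dots\circ\Theta_1(\cdot\,;t)(\lambda).
\]
The map $\Phi:N\times[-1,1]^n\to N$ is smooth. It satisfies
$\Phi(\lambda;0)=\lambda$ and $\Phi(p;\sigma)=y_\sigma$, and more generally
\begin{equation}\label{eq:edge}
\Phi(p;\sigma_1,\dots,\sigma_{j-1},t_j,0,\dots,0)
=\exp_{y_{\sigma|j-1}}(t_jv_{\sigma|j-1}).
\end{equation}
Let $K$ be a compact neighbourhood of $\Phi(p;[-1,1]^n)$ in $N$. We may assume
that $K$ contains the $\eta$-neighbourhood of this set. Let $\Lambda\subset N$ be
a closed ball centred at $p$, so small that
$|\Phi(\lambda;t)-\Phi(p;t)|\leqslant\eta/2$ on $\Lambda\times[-1,1]^n$.

Fix a small $\theta>0$. We construct inductively regular families
$(f_{j,\lambda})_{\lambda\in\Lambda}$, functions $H_j=h_{k_j}$ and positive
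numbers $a_j$, beginning with $f_{0,\lambda}\equiv\lambda$ and $a_0=\delta(o)$.
For a word $\sigma$ of length $j$ let
\[
A_\sigma=\{\zeta\in\partial M:\ H_i(\zeta)=\sigma_i\text{ for }i\leqslant j\}.
\]
At stage $j$, apply Theorem \ref{thm:attach} to the family $f_{j-1,\lambda}$ and
the fields $V_j(f_{j-1,\lambda};H_1,\dots,H_{j-1})$. By that theorem and Lemma
\ref{lem:h}, we can take $k_j$ so large that the new family $f_{j,\lambda}$ and
the function $H_j$ satisfy
\begin{gather}
|f_{j,\lambda}-\Theta_j(f_{j-1,\lambda};H_1,\dots,H_j)|\leqslant\theta
\quad\text{on }M,\label{eq:stage1}\\
|H_j|\leqslant\theta\quad\text{on }\{\delta\geqslant a_{j-1}\},\qquad
\omega(A_\sigma)\geqslant(1-\theta)^j2^{-j}\quad(\sigma\in\{\pm1\}^j).
\label{eq:stage2}
\end{gather}
The first time at which $\delta(Z)\leqslant a$ increases to $\tau$ as
$a\downarrow0$. So we can choose $a_j<a_{j-1}$ such that the corresponding time
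$\tau_j$ satisfies, with probability at least $1-\theta$,
\begin{equation}\label{eq:stage3}
|H_j(Z_t)-H_j(Z_\tau)|\leqslant\theta\qquad(\tau_j\leqslant t\leqslant\tau).
\end{equation}

Put $H=(H_1,\dots,H_n)$. The maps $\Theta_j$ are locally Lipschitz. For small
$\theta$, \eqref{eq:stage1} therefore implies
\[
|f_{n,\lambda}-\Phi(\lambda;H)|\leqslant C\theta\quad\text{on }M,
\]
with $C$ independent of $\theta$ and $\lambda$. Since $|H_j(o)|\leqslant\theta$
for every $j$, we get $|f_{n,\lambda}(o)-\lambda|\leqslant C\theta$. For small
$\theta$, the continuous map $\lambda\mapsto p+\lambda-f_{n,\lambda}(o)$ thus
sends $\Lambda$ into itself. Let $\lambda$ be a fixed point, given by Brouwer's
theorem, and set $f=f_{n,\lambda}$. Then
\[
f(o)=p,\qquad |f-\Phi(p;H)|\leqslant\eta/2+C\theta .
\]
For small $\theta$ this shows that $f(M)\subset K$ and that (1) holds.

With probability at least $1-2n\theta$, the point $Z_\tau$ lies in some
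$A_\sigma$ with $\sigma\in\{\pm1\}^n$, and \eqref{eq:stage3} holds for every $j$.
Consider this event and put $\tau_0=0$. For $t\in[\tau_{j-1},\tau_j]$ we have
$|H_i(Z_t)-\sigma_i|\leqslant\theta$ if $i<j$, by \eqref{eq:stage3}, and
$|H_i(Z_t)|\leqslant\theta$ if $i>j$, by \eqref{eq:stage2}. If $\theta$ is small,
\eqref{eq:edge} shows that $f(Z_t)$ stays within $\eta+s$ of $y_{\sigma|j-1}$
during this interval. The $j$th edge of $c_\sigma$ stays within $s$ of the same
point. In the same way, $f(Z_t)$ stays within $\eta$ of $y_\sigma$ for
$t\in[\tau_n,\tau]$. This proves (2).
\end{proof}

Discrete approximations of martingales on manifolds have been studied by Picard
\cite{Pi} and Arnaudon \cite{Ar}. We need steps of the special form above, and we
obtain them by comparing both processes with an Euler scheme. The following
estimate is of the type familiar from the work of Kurtz and Protter \cite{KP}. It
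is uniform over the driving martingale and over the number of steps.

\begin{lem}\label{lem:euler}
Let $\Gamma$ be smooth and compactly supported on $\R^d$, and let
$\kappa,\eta>0$. The following holds for all $\eps\leqslant\eps_0(\Gamma,\kappa,\eta)$.

Let $W$ be a c\`adl\`ag martingale on $[0,1]$ with $W_0=0$ and
$\E|W_1|^2\leqslant\kappa$. Let $0=T_0\leqslant\dots\leqslant T_r\leqslant1$ be
stopping times such that $D_i=W_{T_i}-W_{T_{i-1}}$ satisfies
$|D_i|\leqslant\eps$. Let $X$ be a c\`adl\`ag adapted process with
\begin{equation}\label{eq:perturbed}
X_t=p+W_t-\frac12\int_0^t\Gamma(X_{s-})\,d[W]_s+A_t,
\end{equation}
where $A_0=0$ and $|A_t-A_s|\leqslant\kappa\eps\tr([W]_t-[W]_s)$ for
$s\leqslant t$. Define
\begin{equation}\label{eq:scheme}
Y_0=p,\qquad Y_i=Y_{i-1}+D_i-\tfrac12\Gamma(Y_{i-1})(D_i,D_i).
\end{equation}
Then $|Y_i-Y_{i-1}|\leqslant\eta$ for all $i$. Moreover, with probability at
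least $1-\eta$, we have $|X_t-Y_i|\leqslant\eta$ for all $i$ and all
$t\in[T_{i-1},T_i]$.
\end{lem}

\begin{proof}
Here constants depend only on $\Gamma$, $d$ and $\kappa$, and $\eps\leqslant1$.
The first assertion is clear for small $\eps$. Put
$Q_i=[W]_{T_i}-[W]_{T_{i-1}}$ and $b_i=\tr Q_i$. By orthogonality and the
Burkholder--Davis--Gundy inequality,
\begin{equation}\label{eq:moments}
\sum_i\E b_i=\sum_i\E|D_i|^2\leqslant\kappa,\qquad
\sum_i\E b_i^2\leqslant C\sum_i\E|D_i|^4\leqslant C\eps^2 .
\end{equation}
The martingale $W_{t\wedge T_i}-W_{t\wedge T_{i-1}}$ has terminal value $D_i$, so
it is bounded by $\eps$. Hence
\begin{equation}\label{eq:osc}
|X_t-X_{T_{i-1}}|\leqslant\eps+Cb_i\qquad(T_{i-1}\leqslant t\leqslant T_i).
\end{equation}
It follows that
\[
X_{T_i}-X_{T_{i-1}}=D_i-\tfrac12\Gamma(X_{T_{i-1}})(D_i,D_i)+\xi_i+R_i,
\]
where
\[
\xi_i=\tfrac12\Gamma(X_{T_{i-1}})(D_i\otimes D_i-Q_i),\qquad
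|R_i|\leqslant C(\eps+b_i)b_i .
\]
The $\xi_i$ are martingale differences. By \eqref{eq:moments} and Doob's
inequality, the random variable $R=\max_j|\sum_{i\leqslant j}(\xi_i+R_i)|$
satisfies $\E R\leqslant C\eps$. The discrete Gronwall inequality, applied to
each sample path, gives
\[
\max_j|X_{T_j}-Y_j|\leqslant R\exp\Big(C\sum_i|D_i|^2\Big).
\]
The sum in the exponent is at most $2\kappa/\eta$ with probability at least
$1-\eta/2$. Also $\E\max_ib_i\leqslant C\eps$ by \eqref{eq:moments}. The lemma now
follows from \eqref{eq:osc} and Markov's inequality.
\end{proof}

\begin{prop}\label{prop:walks}
The law of every martingale $X$ in $N$ with $X_0=p$ is a limit of laws of
geodesic walks from $p$ whose meshes tend to zero.
\end{prop}

\begin{proof}
Let $W$ be the local martingale in \eqref{eq:mart}, with $W_0=0$. By stopping, we
may assume that $X$ stays in a compact set $K$ and that $[W]$ is bounded. Choose
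$a>0$ such that the closed $2a$-neighbourhood of $K$ lies in $N$. Replace
$\Gamma$ by compactly supported symbols on $\R^d$ which agree with it near that
neighbourhood. For small $v$, uniformly in $y$, the new exponential map satisfies
\begin{equation}\label{eq:taylor}
\big|\exp_yv-y-v+\tfrac12\Gamma(y)(v,v)\big|\leqslant\kappa|v|^3
\end{equation}
for some constant $\kappa$. We take $\kappa\geqslant\E|W_1|^2+1$. Fix
$\eta<a/5$, and let $\eps$ be small enough for \eqref{eq:taylor} and Lemma
\ref{lem:euler}.

Put $T_0=0$ and
\[
T_i=1\wedge\inf\{t>T_{i-1}:\ |W_t-W_{T_{i-1}}|=\eps/2\}.
\]
Choose $r$ such that $T_r=1$ with probability at least $1-\eta$. Let $D_i$ be the
corresponding increments, and let $Y$ be the polygon with vertices
\eqref{eq:scheme}. By Lemma \ref{lem:euler}, the Prokhorov distance between the
laws of $X$ and $Y$ is at most $2\eta$.

We next replace the $D_i$ by functions of independent uniform signs
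$\sigma_1,\sigma_2,\dots$. Round each $D_i$ to a fine lattice, with error at most
$\theta$. The conditional mean of each rounded variable, given the previous ones,
then has length at most $\theta$. Approximate the finitely many conditional laws
by laws carried by the same sets, with weights that are multiples of
$2^{-\ell}$. Use $\ell$ new signs to sample each step, and subtract the
conditional means. This produces variables $D_1',\dots,D_r'$ such that $D_i'$ is
a function of $\sigma_1,\dots,\sigma_{i\ell}$ and has mean zero given
$\sigma_1,\dots,\sigma_{(i-1)\ell}$.

If $\theta$ is small and then $\ell$ is large, we have $|D_i'|\leqslant\eps$, and
the law of $(D_i')$ is as close as we wish to that of $(D_i)$. The polygon
\eqref{eq:scheme} depends continuously on the increments. So we can arrange that
$\sum_i\E|D_i'|^2\leqslant\kappa$, and that the law of the polygon $Y'$ built from
the $D_i'$ is within $\eta$ of the law of $Y$.

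Put $n=r\ell$ and
\[
W'_t=\E\Big[\sum_iD_i'\ \Big|\ \sigma_j,\ j\leqslant nt\Big].
\]
The increments of $W'$ between the times $i/r$ are the $D_i'$. Its jump at time
$j/n$ has the form $\sigma_jv_{\sigma|j-1}$. Here
$|v_{\sigma|j-1}|\leqslant\eps$, because both possible new values lie within
$\eps$ of the value at the start of the block. Define $y_\emptyset=p$ and
$y_{\sigma|j}=\exp_{y_{\sigma|j-1}}(\sigma_jv_{\sigma|j-1})$. By
\eqref{eq:taylor}, the process $y_{\sigma|\lfloor nt\rfloor}$ satisfies
\eqref{eq:perturbed} with $W'$ in place of $W$. Lemma \ref{lem:euler} shows that
the laws of $c_\sigma$ and $Y'$ are within $2\eta$. Hence the laws of $c_\sigma$
and $X$ are within $5\eta$.

In particular, $c_\sigma$ leaves the closed $a$-neighbourhood of $K$ with
probability at most $5\eta$. From the first vertex outside this neighbourhood
onwards, replace the vectors $v$ by zero. If $\eps$ was chosen small enough, all
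remaining steps are admissible for the original connection and the mesh is at
most $\eta$. We obtain a geodesic walk whose law is within $10\eta$ of that of
$X$.
\end{proof}

The two propositions together give our first main result.

\begin{thm}\label{thm:main}
Let $N$ be a Riemannian manifold, or more generally a manifold with a
torsion-free connection. Let $X$ be a martingale in $N$ with $X_0=p$. There are
harmonic maps $f_k:M\to N$ with $f_k(o)=p$ such that
$(f_k(Z_t))_{0\leqslant t\leqslant\tau}$ converges in law to $X$ in the space of
unparametrized curves.
\end{thm}

\begin{proof}
Regard $X$ as a martingale in the open set $\widetilde N$ of Lemma
\ref{lem:chart}. In Proposition \ref{prop:realize}, property (1) allows us to
couple $Z$ with a uniformly distributed word $\sigma$ so that
$Z_\tau\in A_\sigma$ with probability at least $1-\eta$. By property (2), the law
of $f(Z)$ is then within $2\eta+2s$ of the law of the walk. Proposition
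\ref{prop:walks} now gives the theorem for $\widetilde N$. Composition with $\pi$
gives it for $N$.
\end{proof}

\begin{rem}
If $X$ stays in an open set $U$, the maps $f_k$ can be taken with values in $U$,
since $U$ is itself a target. The restriction $m\geqslant2$ cannot be removed.
When $M$ is an interval, the curve $f(Z)$ is confined to a single geodesic.
\end{rem}

\section{Convex Envelopes and the Stability of the Dirichlet Problem}

In this section we use harmonic maps to construct convex functions. Let
$\varphi:N\to\R$ be upper semicontinuous and bounded from below. Its convex
envelope $\widehat\varphi$ is the supremum of its convex minorants. This supremum
is locally bounded and convex along geodesics, so it is the largest convex
minorant of $\varphi$.

We first describe convex minorants by means of walks. The iteration below is the
real counterpart of the one used by Edgar \cite{Ed} and in \cite{BS}. When $N$ is
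open in $\R^d$, put
\[
S\varphi(y)=\inf_{v:\,(y,v)\in\cV}\
\tfrac12\big(\varphi(\exp_yv)+\varphi(\exp_y(-v))\big).
\]

\begin{lem}\label{lem:iterate}
Let $N$ be open in $\R^d$. The functions $S^n\varphi$ are upper semicontinuous.
They decrease to a convex function $S^\infty\varphi$ with
$\inf\varphi\leqslant S^\infty\varphi\leqslant\varphi$. Moreover,
\[
S^\infty\varphi(p)=\inf\ 2^{-n}\sum_{\sigma\in\{\pm1\}^n}\varphi(y_\sigma),
\]
where the infimum is over all geodesic walks from $p$, of any length $n$.
\end{lem}

\begin{proof}
Since $\cV$ is open, $S$ preserves upper semicontinuity. The choice $v=0$ shows
that the sequence decreases, and it is bounded below by $\inf\varphi$. By
induction, $S^n\varphi(p)$ is the infimum over walks of length $n$. This proves
the formula.

Let $\gamma$ be a geodesic and $g=S^\infty\varphi\circ\gamma$. The function $g$ is
upper semicontinuous. Passing to the limit in the definition of $S^{n+1}\varphi$,
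we get $2g(t)\leqslant g(t+s)+g(t-s)$ for every $t$ and all small $s$. After an
affine function is subtracted, the first point at which $g$ attains its maximum
on a compact interval therefore cannot be interior. Hence $g$ is convex. Finally,
$S^\infty\varphi$ is locally bounded, so it is continuous.
\end{proof}

\begin{thm}\label{thm:envelope}
Let $N$ be a Riemannian manifold, and let $\varphi:N\to\R$ be upper
semicontinuous and bounded from below. For every $p\in N$,
\[
\widehat\varphi(p)=\inf\Big\{\int_{\partial M}\varphi\circ f\,d\omega:\
f:M\to N\text{ harmonic},\ f(o)=p\Big\}.
\]
\end{thm}

\begin{proof}
For such a map $f$, the function $\widehat\varphi\circ f$ is subharmonic. Hence
$\widehat\varphi(p)\leqslant\int\varphi\circ f\,d\omega$.

For the other inequality, work in $\widetilde N$ with $\psi=\varphi\circ\pi$. The
restriction of $S^\infty\psi$ to $N$ is a convex minorant of $\varphi$, so
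$S^\infty\psi(p)\leqslant\widehat\varphi(p)$. Given $\eps>0$, Lemma
\ref{lem:iterate} provides a walk from $p$ with
$2^{-n}\sum_\sigma\psi(y_\sigma)<\widehat\varphi(p)+\eps$. Let $f_\eta$ be the
maps which Proposition \ref{prop:realize} associates with this walk. Their images
lie in a fixed compact set, on which $\psi$ is bounded. By upper semicontinuity,
\[
\limsup_{\eta\to0}\int_{\partial M}\psi\circ f_\eta\,d\omega
\leqslant2^{-n}\sum_\sigma\psi(y_\sigma)<\widehat\varphi(p)+\eps .
\]
The maps $\pi\circ f_\eta$ are harmonic and send $o$ to $p$, and the theorem
follows.
\end{proof}

The dual statement determines the possible boundary distributions. The inequality
in it is the one by which \'Emery and Mokobodzki \cite{EM} define the barycentres
of a measure.

\begin{cor}\label{cor:jensen}
Let $\mu$ be a probability measure on a Riemannian manifold $N$. It is a weak
limit of measures $f_*\omega$, with $f:M\to N$ harmonic and $f(o)=p$, if and only
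if $u(p)\leqslant\int u\,d\mu$ for every bounded convex function $u$ on $N$.
\end{cor}

\begin{proof}
Necessity follows from Theorem \ref{thm:known}(2). For sufficiency, consider the
laws of $\pi(y_\sigma)$, with $\sigma$ uniform in $\{\pm1\}^n$, for all geodesic
walks from $p$ in $\widetilde N$. Let $J$ be the weak closure of this set of
laws. By Proposition \ref{prop:realize} it is enough to prove that $\mu\in J$.

Two walks can be given the same length by adding steps with $v=0$. They can then
be joined by an initial step with $v=0$. Thus $J$ contains the midpoint of any
two of its elements, and so it is convex. If $\mu\notin J$, the Hahn--Banach
theorem gives a bounded continuous $\varphi$ with
\[
\int\varphi\,d\mu<\inf_{\nu\in J}\int\varphi\,d\nu=u(p),
\qquad u=S^\infty(\varphi\circ\pi)|_N .
\]
Since $u$ is bounded and convex and $u\leqslant\varphi$, this contradicts the
assumption on $\mu$.
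\end{proof}

\begin{example}
On a closed connected Riemannian manifold all convex functions are constant.
Every probability measure on it is therefore a limit of boundary distributions of
harmonic discs with any prescribed centre.
\end{example}

We now apply Theorem \ref{thm:envelope} to a product. In the following theorem
the implication from (1) to (2) is Kendall's argument \cite{Ke1}. The new part is
the converse.

\begin{thm}\label{thm:kendall}
Let $K$ be a compact subset of a connected Riemannian manifold $N$ with distance
$d_N$. The following are equivalent.

(1) Some open neighbourhood $U$ of $K$ has convex geometry. That is, there is a
convex function $\Xi:U\times U\to[0,\infty)$ whose zero set is the diagonal.

(2) Some open neighbourhood $U$ of $K$ has the following property. For every
$\eps>0$ there is $\eps'>0$ such that, for all harmonic maps $f,g:M\to U$,
\[
\int_{\partial M}d_N(f,g)\,d\omega<\eps'\quad\Longrightarrow\quad
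d_N(f(o),g(o))<\eps .
\]
\end{thm}

\begin{proof}
A map into a Riemannian product is harmonic exactly when its two components are
harmonic.

Assume (1), and let $U'$ be a neighbourhood of $K$ which is relatively compact in
$U$. Fix $\eps>0$. By compactness, there is $c>0$ such that $\Xi\geqslant2c$ on
the part of $U'\times U'$ where $d_N\geqslant\eps$. There is also $C$ such that
$\Xi\leqslant c+Cd_N$ on $U'\times U'$. If $f,g:M\to U'$ are harmonic, then
$\Xi(f,g)$ is subharmonic, and so
\[
\Xi(f(o),g(o))\leqslant c+C\int_{\partial M}d_N(f,g)\,d\omega .
\]
Thus (2) holds for $U'$ with $\eps'=c/C$.

Assume (2), and let $\Xi$ be the convex envelope of $d_N$ on the manifold
$U\times U$. Since $0\leqslant\Xi\leqslant d_N$, it vanishes on the diagonal. Let
$y\neq y'$ be points of $U$ and put $\eps=d_N(y,y')$. Theorem \ref{thm:envelope}
and (2) give $\Xi(y,y')\geqslant\eps'>0$.
\end{proof}

\begin{rem}
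Condition (1) does not involve $M$ or $o$. Stability in the mean for harmonic
discs therefore implies the same stability, in a slightly smaller neighbourhood
of $K$, for harmonic maps from every compact domain.
\end{rem}

\section{Fatou's Theorem for Harmonic Maps and Strictly Convex Functions}

We finally determine the compact sets near which harmonic maps have radial limits
almost everywhere. In the absence of a strictly convex function, we shall find
two points which no convex function can distinguish. We then move most of the
boundary values of a harmonic map back and forth between these points, infinitely
many times, while changing the map less and less in the interior.

This requires a relative form of Theorem \ref{thm:envelope}, which starts from a
given map instead of a point.

\begin{prop}\label{prop:relative}
Let $N$ be open in $\R^d$, let $\varphi:N\to[0,1]$ be upper semicontinuous, and
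let $f:M\to N$ be a regular harmonic map. For every compact subset $L$ of the
interior of $M$ and every $\eta>0$, there is a regular harmonic map $F:M\to N$
with $|F-f|\leqslant\eta$ on $L$ and
\[
\int_{\partial M}\varphi\circ F\,d\omega\leqslant
\int_{\partial M}(S^\infty\varphi)\circ f\,d\omega+\eta .
\]
\end{prop}

\begin{proof}
It suffices to prove this with $S\varphi$ in place of $S^\infty\varphi$. Indeed,
we can then apply the result successively to
$S^{n-1}\varphi,\dots,S\varphi,\varphi$, and use the convergence of
$\int(S^n\varphi)\circ f\,d\omega$ to $\int(S^\infty\varphi)\circ f\,d\omega$.

Since $(S\varphi)\circ f$ is upper semicontinuous, there is a continuous function
$b>(S\varphi)\circ f$ on $\partial M$ with
$\int b\,d\omega<\int(S\varphi)\circ f\,d\omega+\eta/2$. By the definition of
$S$, we can cover $\partial M$ by finitely many open sets $O_i\subset M$ and
choose vectors $v_i$ such that $(f,v_i)\in\cV$ on $O_i$ and
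\[
\tfrac12\big(\varphi(\exp_fv_i)+\varphi(\exp_f(-v_i))\big)<b
\quad\text{on }O_i\cap\partial M .
\]
Choose disjoint compact sets $C_i\subset O_i\cap\partial M$ of total measure at
least $1-\eta/2$. Choose smooth functions $\chi_i:M\to[0,1]$ with disjoint
supports contained in the $O_i$, such that $\chi_i=1$ on $C_i$. The field
$V=\sum_i\chi_iv_i$ satisfies $(f,V)\in\cV$ everywhere.

Let $F_k$ be the maps given by Theorem \ref{thm:attach}. They converge to $f$
uniformly on $L$. By Lemma \ref{lem:h}(1),
\[
\lim_{k\to\infty}\int\varphi\circ F_k\,d\omega
=\int\tfrac12\big(\varphi(\exp_fV)+\varphi(\exp_f(-V))\big)\,d\omega
\leqslant\int b\,d\omega+\frac\eta2 .
\]
We take $F=F_k$ for a large $k$.
\end{proof}

The next lemma supplies the two points. A related passage from convex geometry to
strict convexity appears in \cite{Ke2}.

\begin{lem}\label{lem:twopoints}
Let $K$ be a compact subset of a Riemannian manifold $N$, and suppose that no
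neighbourhood of $K$ carries a strictly convex function. For every open
$U\supset K$ there are distinct points $y_0,y_1\in K$ such that $u(y_0)=u(y_1)$
for all convex functions $u$ on $U$.
\end{lem}

\begin{proof}
Consider the compact space of unit tangent vectors based at points of $K$. The
functions $v\mapsto\Hess\psi(v,v)$, with $\psi\in C^\infty(N)$, form a linear
space of continuous functions on it. By assumption, this space does not meet the
open cone of positive functions. The Hahn--Banach theorem gives a probability
measure $\mu$ with
\begin{equation}\label{eq:annihilate}
\int\Hess\psi(v,v)\,d\mu(v)=0\qquad(\psi\in C^\infty(N)).
\end{equation}
Let $\Sigma\subset K$ be the projection of its support.

Suppose that the convex functions on $U$ separate the points of $K$. Since
$C(\Sigma)$ is separable, a sequence $u_1,u_2,\dots$ of them separates the points
of $\Sigma$. After adding constants and multiplying by positive numbers, we may
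assume that $0\leqslant u_i\leqslant2^{-i}$ on $\Sigma$. Let $y$ maximize
$\sum_iu_i^2$ on $\Sigma$. For every other point $y'\in\Sigma$,
\[
\sum_iu_i(y)u_i(y')<\frac12\sum_i\big(u_i(y)^2+u_i(y')^2\big)
\leqslant\sum_iu_i(y)^2 .
\]
Let $D$ be a small open ball centred at $y$. We choose it so that $\overline D$
is a compact subset of $U$, and so that the squared distance $\rho$ from $y$ is
strictly convex near $\overline D$. A sufficiently long partial sum $u$ of the
series $\sum_iu_i(y)u_i$ is convex, and it is larger at $y$ than anywhere on
$\Sigma\cap\partial D$. Apply Theorem \ref{thm:known}(1) to $u+\eps\rho$ with
$\eps$ small. We obtain a strictly convex function $u'$ near $\overline D$ and a
number $c$ such that $u'(y)>c$, while $u'<c$ on $\Sigma\cap\partial D$.

Let $\chi:\R\to\R$ be smooth and convex, with $\chi=0$ on $(-\infty,c]$ and
$\chi'>0$ on $(c,\infty)$. The function which equals $\chi\circ u'$ on $D$ and
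zero elsewhere is smooth near $\Sigma$. It therefore agrees near $\Sigma$ with
some $\psi\in C^\infty(N)$. The Hessian of $\psi$ is nonnegative on $\Sigma$ and
positive definite at $y$. Since some vector based at $y$ lies in the support of
$\mu$, this contradicts \eqref{eq:annihilate}.
\end{proof}

From now on $M$ is the closure of the open unit ball $\mathbb B\subset\R^m$, with
$m\geqslant2$ and $o=0$. Thus $\omega$ is the normalized surface measure. Part
(1) of the following theorem is a standard consequence of classical potential
theory. Part (2) shows that its hypothesis is necessary.

\begin{thm}\label{thm:fatou}
Let $K$ be a compact subset of a Riemannian manifold $N$.

(1) Suppose that some neighbourhood of $K$ carries a strictly convex function.
Then $K$ has an open neighbourhood $U$ such that every harmonic map
$f:\mathbb B\to U$ has radial limits in $N$ at $\omega$-almost every point.

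(2) Suppose that no neighbourhood of $K$ carries a strictly convex function. Then
for every open $U\supset K$ and every $\eta>0$ there is a harmonic map
$f:\mathbb B\to U$ whose radial limit exists only on a set of measure at most
$\eta$.
\end{thm}

\begin{proof}
(1) Let $\rho$ be strictly convex near the closure of a relatively compact open
set $U\supset K$. Embed $N$ in a Euclidean space, with coordinate functions
$x^i$. For large $C$, the functions $C\rho$ and $C\rho+x^i$ are convex and bounded
on $U$. Hence each $x^i\circ f$ is a difference of two bounded subharmonic
functions. By the theorem of Littlewood and Privalov, a bounded subharmonic
function on $\mathbb B$ has radial limits almost everywhere (see
\cite[Chapter 4]{AG}).

(2) Take $y_0,y_1$ from Lemma \ref{lem:twopoints}, and put $y_j=y_{j-2}$ for
$j\geqslant2$. Apply Lemma \ref{lem:chart} to $U$, obtaining
$\pi:\widetilde U\to U$. A convex function on $\widetilde U$ restricts to a convex
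function on $U$, so it takes equal values at $y_0$ and $y_1$. Let $w$ be the
supremum of all convex functions $\widetilde U\to[0,1]$ which vanish at these two
points. Then $w$ is bounded and convex along geodesics, so it is continuous. It
vanishes at $y_0$ and $y_1$.

For $j\geqslant1$ put $\eta_j=2^{-j-2}\eta$. Let $O_j\subset\widetilde U$ be an
open Euclidean ball centred at $y_j$, of radius at most $2^{-j}$, on which
$w\leqslant\eta_j$. Let $\varphi_j$ be the indicator function of
$\widetilde U\setminus O_j$, which is upper semicontinuous. The convex function
$S^\infty\varphi_j$ takes values in $[0,1]$ and vanishes at $y_j$. It therefore
vanishes at both points, and
\begin{equation}\label{eq:sandwich}
S^\infty\varphi_j\leqslant w\leqslant\varphi_j+\eta_j .
\end{equation}

We construct regular harmonic maps $f_j:M\to\widetilde U$, beginning with
$f_0\equiv y_0$. Once $f_j$ is known, choose $r_j\in(1-2^{-j},1)$, larger than
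the previous radii, such that
\[
|f_j(r_j\zeta)-f_j(\zeta)|\leqslant2^{-j}\qquad(\zeta\in\partial\mathbb B).
\]
Choose also $\eps_j\in(0,2^{-j}]$ such that the closed $2\eps_j$-neighbourhood of
$f_j(M)$ lies in $\widetilde U$, and such that $\eps_j\leqslant\eps_{j-1}/2$ if
$j\geqslant1$. Proposition \ref{prop:relative} and \eqref{eq:sandwich} give a
regular harmonic map $f_{j+1}$ with
\[
|f_{j+1}-f_j|\leqslant\eps_j\quad\text{on }\{|x|\leqslant r_j\},\qquad
\int\varphi_{j+1}\circ f_{j+1}\,d\omega\leqslant\int w\circ f_j\,d\omega+\eta_{j+1}.
\]
By \eqref{eq:sandwich} and induction,
$\int w\circ f_j\,d\omega\leqslant2(\eta_1+\dots+\eta_j)$. Consequently
\begin{equation}\label{eq:most}
\omega\{\zeta:\ f_j(\zeta)\notin O_j\}=\int\varphi_j\circ f_j\,d\omega
\leqslant\eta/2\qquad(j\geqslant1).
\end{equation}

The maps $f_j$ converge locally uniformly on $\mathbb B$ to a map $F$, and
$|F-f_j|\leqslant2\eps_j$ on $\{|x|\leqslant r_j\}$. In particular $F$ takes
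values in $\widetilde U$. The map $f=\pi\circ F:\mathbb B\to U$ is the locally
uniform limit of the harmonic maps $\pi\circ f_j$. By Theorem \ref{thm:known}(3)
it is harmonic.

If $f_j(\zeta)\in O_j$, then $|F(r_j\zeta)-y_j|\leqslant4\cdot2^{-j}$. By
\eqref{eq:most}, the set of $\zeta$ for which this happens for infinitely many
even $j$ has measure at least $1-\eta/2$. The same holds for odd $j$. On the
intersection of these two sets, both $y_0$ and $y_1$ are limit points of
$f(r\zeta)$ as $r\uparrow1$. The intersection has measure at least $1-\eta$,
which proves (2).
\end{proof}

\begin{cor}
Let $N$ be a Riemannian manifold. All harmonic maps $\mathbb B\to N$ with
relatively compact image have radial limits almost everywhere if and only if
every compact subset of $N$ has a neighbourhood carrying a strictly convex
function.
\end{cor}

\begin{proof}
Apply part (1) of Theorem \ref{thm:fatou} to the closure of the image, and apply
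part (2) with $U$ relatively compact.
\end{proof}

\begin{example}
The obvious obstruction to Fatou's theorem is a closed geodesic $\gamma$, which
can be composed with an unbounded harmonic function. Theorem \ref{thm:fatou} shows
that the failure need not come from geodesics at all. Amar \cite{Am} and Lam
\cite{La} have recently constructed simple compact manifolds which admit no
strictly convex foliation, and hence no strictly convex function. Let $K$ be such
a manifold, and let $N$ be the interior of a slightly larger simple manifold. Any
two points of $N$ are joined by a unique geodesic, and every maximal geodesic
leaves every compact set. Nevertheless Fatou's theorem fails for harmonic discs
with relatively compact image in $N$.
\end{example}

\begin{rem}
Two questions are not answered by our method. Each use of Proposition
\ref{prop:relative} gives up a small part of the boundary, and we do not know
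whether $\eta=0$ is always possible in Theorem \ref{thm:fatou}(2). For the same
reason, Theorem \ref{thm:kendall} concerns boundary values which are close in the
mean. We do not know whether stability for uniformly close boundary values
already forces convex geometry.
\end{rem}

\begin{thebibliography}{99}

\bibitem{ADFL} A. Alarc\'on, B. Drinovec Drnov\v sek, F. Forstneri\v c and
F. J. L\'opez, Minimal surfaces in minimally convex domains,
\emph{Trans. Amer. Math. Soc.} 371 (2019), 1735--1770.

\bibitem{Am} S. Amar, A simple manifold with no convex foliation in three
dimensions and above, arXiv:2611.39351, 2026.

\bibitem{AG} D. H. Armitage and S. J. Gardiner, \emph{Classical Potential
Theory}, Springer, 2001.

\bibitem{Ar} M. Arnaudon, Barycentres convexes et approximations des martingales
continues dans les vari\'et\'es, \emph{S\'eminaire de Probabilit\'es XXIX},
Lecture Notes in Math. 1613, Springer, 1995, 70--85.

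\bibitem{AJ} R. Assimos and J. Jost, Harmonic maps from surfaces of arbitrary
genus into spheres, \emph{Calc. Var. Partial Differential Equations} 62 (2023).

\bibitem{ACM} P. Avil\'es, H. I. Choi and M. Micallef, Boundary behavior of
harmonic maps on non-smooth domains and complete negatively curved manifolds,
\emph{J. Funct. Anal.} 99 (1991), 293--331.

\bibitem{BH} Y. Benoist and D. Hulin, Bounded harmonic maps,
\emph{Geom. Dedicata} 217 (2023).

\bibitem{Bo} J. Bourgain, Some remarks on Banach spaces in which martingale
difference sequences are unconditional, \emph{Ark. Mat.} 21 (1983), 163--168.

\bibitem{BS} S. Bu and W. Schachermayer, Approximation of Jensen measures by
image measures under holomorphic functions and applications,
\emph{Trans. Amer. Math. Soc.} 331 (1992), 585--608.

\bibitem{Da} R. W. R. Darling, Martingales in manifolds: definition, examples and
behaviour under maps, \emph{S\'eminaire de Probabilit\'es XVI, Suppl\'ement},
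Lecture Notes in Math. 921, Springer, 1982, 217--236.

\bibitem{DF} B. Drinovec Drnov\v sek and F. Forstneri\v c, Minimal hulls of
compact sets in $\R^3$, \emph{Trans. Amer. Math. Soc.} 368 (2016), 7477--7506.

\bibitem{Ed} G. A. Edgar, Complex martingale convergence, \emph{Banach Spaces},
Lecture Notes in Math. 1166, Springer, 1985, 38--59.

\bibitem{Em} M. \'Emery, \emph{Stochastic Calculus in Manifolds}, Springer, 1989.

\bibitem{EM} M. \'Emery and G. Mokobodzki, Sur le barycentre d'une probabilit\'e
dans une vari\'et\'e, \emph{S\'eminaire de Probabilit\'es XXV}, Lecture Notes in
Math. 1485, Springer, 1991, 220--233.

\bibitem{GH} M. Giaquinta and S. Hildebrandt, A priori estimates for harmonic
mappings, \emph{J. Reine Angew. Math.} 336 (1982), 124--164.

\bibitem{GW} R. E. Greene and H. Wu, $C^\infty$ convex functions and manifolds of
positive curvature, \emph{Acta Math.} 137 (1976), 209--245.

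\bibitem{HKW} S. Hildebrandt, H. Kaul and K.-O. Widman, An existence theorem for
harmonic mappings of Riemannian manifolds, \emph{Acta Math.} 138 (1977), 1--16.

\bibitem{Is} T. Ishihara, A mapping of Riemannian manifolds which preserves
harmonic functions, \emph{J. Math. Kyoto Univ.} 19 (1979), 215--229.

\bibitem{JK} W. J\"ager and H. Kaul, Uniqueness and stability of harmonic maps
and their Jacobi fields, \emph{Manuscripta Math.} 28 (1979), 269--291.

\bibitem{Ke1} W. S. Kendall, Probability, convexity, and harmonic maps with small
image I: uniqueness and fine existence, \emph{Proc. London Math. Soc.} (3) 61
(1990), 371--406.

\bibitem{Ke2} W. S. Kendall, Convex geometry and nonconfluent
$\Gamma$-martingales I: tightness and strict convexity, \emph{Stochastic
Analysis}, London Math. Soc. Lecture Note Ser. 167, Cambridge Univ. Press, 1991,
163--178.

\bibitem{Ke3} W. S. Kendall, Convex geometry and nonconfluent
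$\Gamma$-martingales II: well-posedness and $\Gamma$-martingale convergence,
\emph{Stochastics Stochastics Rep.} 38 (1992), 135--147.

\bibitem{Ke4} W. S. Kendall, The Propeller: a counterexample to a conjectured
criterion for the existence of certain convex functions,
\emph{J. London Math. Soc.} (2) 46 (1992), 364--374.

\bibitem{KP} T. G. Kurtz and P. Protter, Weak limit theorems for stochastic
integrals and stochastic differential equations, \emph{Ann. Probab.} 19 (1991),
1035--1070.

\bibitem{La} K. Lam, Simple manifolds need not admit strictly convex foliations,
arXiv:2611.39358, 2026.

\bibitem{Me} P.-A. Meyer, G\'eom\'etrie stochastique sans larmes,
\emph{S\'eminaire de Probabilit\'es XV}, Lecture Notes in Math. 850, Springer,
1981, 44--102.

\bibitem{Pi} J. Picard, Barycentres et martingales sur une vari\'et\'e,
\emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 30 (1994), 647--702.

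\bibitem{Po} E. A. Poletsky, Plurisubharmonic functions as solutions of
variational problems, \emph{Proc. Sympos. Pure Math.} 52, Part 1 (1991),
163--171.

\bibitem{Ro} J.-P. Rosay, Poletsky theory of disks on holomorphic manifolds,
\emph{Indiana Univ. Math. J.} 52 (2003), 157--169.

\bibitem{Te} R. Tevzadze, Solvability of backward stochastic differential
equations with quadratic growth, \emph{Stochastic Process. Appl.} 118 (2008),
503--515.

\bibitem{Wo} T. H. Wolff, Gap series constructions for the $p$-Laplacian,
\emph{J. Anal. Math.} 102 (2007), 371--394.

\end{thebibliography}

\end{document}
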